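\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\bf Lifshitz law for the dynamical $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} We prove the Lifshitz law for the dynamical $\Phi^4_3$ model at low temperature. With noise of fixed strength, a droplet of one phase inside the other, with diameter of order $L$, disappears on the time scale $L^{2+o(1)}$. The proof rests on a probabilistic maximum principle, in which the subsolutions are metastable measures moving at constant speed. The singular drift needed to move them is controlled by stochastic localization and Gaussian domination.

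\vspace{1mm}
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 82C24, 81T08}

\vspace{1mm}
\noindent{\footnotesize{\bf Keywords}: $\Phi^4_3$ model, phase coexistence, Lifshitz law, maximum principle, stochastic localization}

\section{Introduction}

The Euclidean $\Phi^4_3$ field with coupling $\lambda>0$ and mass parameter $\mu\in\mathbb R$ is the probability measure formally proportional to
$$\exp\Big(-\int\big(\tfrac12|\nabla\phi|^2+\tfrac\mu2\phi^2+\tfrac\lambda4\phi^4\big)dx\Big)\prod_xd\phi(x);$$
see [GJ87]. Stochastic quantization [PW81] realizes it as the equilibrium of
\begin{equation}\label{spde}
\partial_t\Phi=\Delta\Phi-\lambda\Phi^3-(\mu-\infty)\Phi+\sqrt2\,\xi,
\end{equation}
where $\xi$ is space-time white noise and $\infty$ stands for the renormalization. Local solutions of \eqref{spde} were constructed in [Hai14, CC18], global solutions on the torus in [MW17], and solutions on $\mathbb R^3$ in [GH19, DHYZ25]. Lattice approximations converge by [HM18, ZZ18].

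One reason for studying \eqref{spde} is weak universality. Weakly nonlinear models of phase coexistence near a bifurcation point converge to it after rescaling. This was proved on the torus by Hairer and Xu [HX18] and Furlan and Gubinelli [FG19], and on the whole space by Zhu and Zhu [ZZ23]. These theorems concern bounded macroscopic times. They leave open how the limit itself behaves at large scales when two phases are present, that is, how the boundary between the phases moves. What is known about large volumes mainly concerns the one-phase region [BD24, DHYZ25]. At low temperature there are two phases [FSS76], and Chandra, Gunaratnam and Weber [CGW22] showed that passing from one to the other takes a time at least exponential in the cross-section of the torus.

Lifshitz [Lif62] and Allen and Cahn [AC79] predicted that phase boundaries move by mean curvature; see also [Spo93]. In particular a droplet of diameter $L$ should live for a time of order $L^2$. This is the \emph{Lifshitz law}. For the Ising model at zero temperature it is known, up to logarithms when $d\ge3$ [FoSS02, CMST11, Lac13]. For the stochastic Allen--Cahn equation, motion by curvature has been derived for regularized noise that vanishes in the limit [Fun99, Web10]. At a fixed positive temperature there are lower bounds for the Ising model [BM02], but the best upper bound we know of, in $d=2$, is quasi-polynomial [LMST13]. In this paper we prove both bounds for \eqref{spde}, with the exponent $2$. We are not aware of an earlier proof of the Lifshitz exponent for a short-range model at fixed positive temperature.

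We now describe the framework. Let $L$ and $\eps^{-1}$ be powers of $2$. On the lattice $(\eps\mathbb Z/L\mathbb Z)^3$ consider
\begin{equation}\label{meas}
\nu(d\phi)\propto\exp\Big(-\int\big(\tfrac12|\nabla\phi|^2+\tfrac{\mu+a_\eps}2\phi^2+\tfrac\lambda4\phi^4\big)\Big)d\phi ,
\end{equation}
where $\int=\eps^3\sum_x$, the gradient is discrete, and $a_\eps$ is the usual counterterm. Changing the renormalization scheme changes $a_\eps$ by a bounded amount, which plays no role below. For fixed $L$, as $\eps\to0$, this measure and its stationary Langevin dynamics converge in law to the $\Phi^4_3$ measure on $(\mathbb R/L\mathbb Z)^3$ and to the stationary solution of \eqref{spde} [HM18, ZZ18, CGW22]. We denote the limiting measure by $\nu$ as well. Write $\phi(f)=\int\phi f$ and $\nu_h\propto e^{\phi(h)}\nu$.

A \emph{block} is a unit cube $\square$ with integer corners, and $\phi(\square)=\phi(1_\square)$. Given $m_0>0$, a block is \emph{good} if $\phi(\square')>2m_0$ for all $27$ blocks $\square'$ touching it (itself included), or $\phi(\square')<-2m_0$ for all of them. Otherwise it is \emph{bad}. Low temperature enters only through the following Peierls bound, in which $b_0$ is an absolute constant fixed in Lemma \ref{pure}.

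\begin{assumption}\label{ass}
There is $m_0>0$ such that, for all large $L$ and every set $S$ of blocks, the continuum measure satisfies
$$\nu(\text{all blocks of $S$ are bad})\le e^{-b_0|S|}.$$
\end{assumption}

By the Peierls bound of [CGW22, Section 3], Assumption \ref{ass} holds for the potential $\beta^{-1}(\phi^2-\beta)^2$ for all large $\beta$, with $m_0=\sqrt\beta/5$. Their bound has a constant of order $\sqrt\beta$ in place of $b_0$. Up to the choice of the unit of length, this is the regime where $\mu$ is very negative.

We prepare a droplet with an external field and then switch the field off. Let $\kappa$ be a small negative power of $2$, let $B$ be a cube of side $R=\kappa L$ made of blocks, and set
$$g=\frac1{\kappa^2L},\qquad h_0=g\,(1_{B^c}-1_B).$$
Let $\Phi$ solve \eqref{spde} on $(\mathbb R/L\mathbb Z)^3$, without any external field, with initial law $\nu_{h_0}$. The expected fraction of $B$ occupied by the plus phase is
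$$\mathsf p(t)=\frac1{|B|}\sum_{\square\subset B}\mathbb P\big(\Phi_t(\square)>0\big).$$

\begin{theorem}\label{main}
Under Assumption \ref{ass}, for every sufficiently small $\kappa$ there is $c>0$ with the following property. For every $\delta\in(0,1)$ and all large $L$,
\begin{align}
\mathsf p(t)&\le\tfrac14\qquad\text{for }\ 0\le t\le L^{2-\delta},\label{low}\\
\mathsf p(t)&\ge\tfrac34\qquad\text{for }\ L^{2+\delta}\le t\le e^{cL^2}.\label{up}
\end{align}
\end{theorem}

\begin{remark}
i) The parameters $\lambda,\mu$ and the strength of the noise stay fixed as $L\to\infty$. Some upper restriction on $t$ in \eqref{up} is necessary, because the torus eventually forgets its phase.

ii) We prove \eqref{low} and \eqref{up} for the lattice dynamics with $\eps\le\eps_0(L)$, and then pass to the limit. In the variables $u(t,x)=\eps^{1/2}\phi_{\eps^2t}(\eps x)$ this dynamics is a reaction-diffusion model on the unit lattice with cubic coefficient $\eps\lambda$. So the theorem also holds for these weakly nonlinear models. By monotonicity, \eqref{up} remains true for any preparing field $h\ge h_0$.

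iii) We obtain the exponent, but not convergence to mean curvature flow. We work on tori of side comparable to the droplet, and we do not verify Assumption \ref{ass} up to the critical point.
\end{remark}

The difficult half is \eqref{up}. We add to the droplet a uniform negative field of order $1/L$. This field is too weak to destroy the surrounding plus phase, and the resulting metastable measure is a strict subsolution of the zero field dynamics. We show that it remains a subsolution when it is translated at speed $L^{-1-\delta}$. Moving it in a suitable direction then carries the droplet away from $B$. No interface has to be defined or followed.

For a deterministic equation this is the familiar sliding argument, and it works because the drift $\nabla\phi$ is bounded. Here $\nabla\phi$ has regularity $-\frac32-$. We replace it by a vector field that moves the measure in the same way and is locally square integrable, with all moments (Lemma \ref{Vbound}). This step uses the continuous translation symmetry of the limit and has no counterpart at fixed lattice spacing.

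Several ideas come from earlier work. Combining stochastic localization [Eld13] with the inequality of Ding, Song and Sun [DSS23] is due to Bauerschmidt and Dagallier [BD24]. Lemma \ref{resp} is a positivity preserving version of the transport maps in [She24]. Adding a drift that makes a dynamics follow a prescribed family of measures appears in [VJ08]. The test function used for \eqref{low} is in the spirit of [BM02].

The paper is arranged as follows. Section 2 collects the known estimates that we use. Section 3 decomposes the measure and constructs the vector field. Section 4 contains the uniform estimates, the maximum principle and the proof of Theorem \ref{main}. Two equilibrium estimates are postponed to Appendix A.

\section{Preliminaries}

From now on all objects live on the lattice, and lattice functions are identified with piecewise constant functions. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2$ on the torus, and $\|f\|_z$ for the $L^2$ norm on the block with corner $z$. The symbol $D$ denotes the $L^2$ gradient with respect to a field variable, while $\nabla$ is the spatial gradient. All estimates are for large $L$ and $\eps\le\eps_0(L)$. Constants, including those in $\lesssim$, do not depend on $L$ or $\eps$, and $o(1)$ refers to $L\to\infty$. For $\eps\le\eps_0(L)$, Assumption \ref{ass} holds on the lattice with $b_0-1$ in place of $b_0$, since being bad is a closed condition.

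\subsection{Correlation inequalities}

Let $P_t$ be the Langevin semigroup of \eqref{meas} and $\LL$ its generator, so that $\nu(H\LL F)=-\nu\la DH,DF\ra$. The drift is cooperative, hence $P_t$ preserves increasing functions. Put $\FF[h]=\log\nu(e^{\phi(h)})$ and $\mathfrak m(g)=\nu_g(\phi(0))$. We use the following facts [SG73, GJ87].
\begin{itemize}
\item (FKG) If $d\pi/d\nu_h$ is increasing (decreasing), then $\pi\ge\nu_h$ ($\pi\le\nu_h$) in the stochastic order.
\item (Griffiths) $\FF[h]\le\FF[|h|]$.
\item (GHS) $\mathfrak m$ is concave on $[0,\infty)$.
\end{itemize}
We also use the a priori bound $\mathfrak m(1)\lesssim1$. It follows from the local bound [MoW20, Theorem 2.1], in which a constant field can be absorbed into the noise, and from convergence at fixed $L$.

If $\nu_{-1}\le\pi\le\nu_1$ and $f\ge0$, then
\begin{equation}\label{mom}
\log\pi\big(e^{\pm\phi(f)}\big)\le\int_0^1\nu_{1+rf}(\phi(f))\,dr\le\mathfrak m(1+\|f\|_\infty)\|f\|_{L^1}\lesssim(1+\|f\|_\infty)\|f\|_{L^1}.
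\end{equation}
In particular $\pi|\phi(f)|\lesssim\|f\|_{L^1}^{1/2}$ when $|f|\le1$ and $\|f\|_{L^1}\le1$. Thus $\phi(\square)$ and $\phi(h_0)$ can be approximated using smooth test functions, uniformly in $\eps$.

Fix a smooth, odd, nondecreasing function $\varsigma$ with $\varsigma=1$ on $[m_0,\infty)$. For a union of blocks $Q$ set
$$\sigma_Q(\phi)=\frac1{|Q|}\sum_{\square\subset Q}\varsigma(\phi(\square)),$$
and write $\sigma$ when $Q$ is the whole torus. Since $\varsigma(y)\le1_{y>0}\le1+\varsigma(y)$,
\begin{equation}\label{ps}
\nu_{h_0}(P_t\sigma_B)\le\mathsf p(t)\le1+\nu_{h_0}(P_t\sigma_B).
\end{equation}
The quantity $\nu_{h_0}(P_t\sigma_B)$ is an expectation for the stationary process with the uniformly integrable weight $e^{\phi(h_0)}$, so it converges as $\eps\to0$. It therefore suffices to estimate it on the lattice.

\subsection{A massive reference measure}

Let $\mu_*$ be a large constant. Let $\nu_*$ be the measure \eqref{meas} with mass parameter $\mu_*$ and with the counterterm computed at mass $\mu_*$, as in [BD24]. Then
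$$\nu\propto e^{\frac s2\|\phi\|^2}\nu_*,$$
where $s$ is bounded above and can be made as large as we like. We take $s\ge1$ so large that a centred normal variable of variance $1/s$ exceeds $m_0$ in absolute value with probability at most $10^{-4}$.

For $r\ge0$ let $G^r$ be the two-point function of the measure proportional to $e^{-r\|\phi\|^2/2}\nu_*$, and let $\CC^r=(\mu_*+r-\Delta)^{-1}$. Put $G=G^0$, and let $\CC_0$ be $(-\Delta)^{-1}$ on functions of mean zero and $0$ on constants. Finally set
$$W(j)=\log\nu_*(e^{\phi(j)}),\qquad m(j)=DW(j),\qquad\nu_*^j\propto e^{\phi(j)}\nu_* .$$

\begin{lemma}\label{ref}
For $\mu_*$ large enough the following hold.

i) For every $j$ and $r\ge0$, the covariance kernel of the measure proportional to $e^{-r\|\phi\|^2/2}\nu_*^j$ lies pointwise between $0$ and $G^r$.

ii) $\int_0^\infty\|G^r-\CC^r\|_{L^1}dr\lesssim1$ and $|G(0)-\CC^0(0)|\lesssim1$.

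iii) $W(f)\le\frac12\la f,\CC_0f\ra$ for every $f$ of mean zero.

iv) There is $\alpha>0$ such that $\|1_\square G1_{\square'}\|_{L^2\to L^2}\lesssim e^{-\alpha\,\mathrm{dist}(\square,\square')}$. In particular $\chi:=\|G\|_{L^1}\lesssim1$.
\end{lemma}

\begin{proof}
Part i) is the inequality of [DSS23] in the form given in [BD24, Section 2]. Part ii) is the bound of [BFS83], in the form given in [BD24, Section 4]. Part iii) is Gaussian domination [FSS76].

For iv) we recall the standard argument. Let $\mathcal A$ be the self-adjoint Helffer--Sj\"ostrand operator of $\nu_*$ on vector fields [HS94]. It is the sum of minus the generator, $-\Delta$ and a multiplication operator, and $\la f,Gf'\ra=\nu_*\la f,\mathcal A^{-1}f'\ra$. Its semigroup improves positivity. Hence its ground state is not orthogonal to the gradient field $D\phi(1)=1$, and its lowest eigenvalue is at least the spectral gap of $\nu_*$. This gap is bounded below uniformly by [BD24, Theorem 1.1(ii)]. For a $1$-Lipschitz function $d$ on the torus, conjugation by $e^{\alpha d}$ lowers the real part of $\mathcal A$ by at most $C\alpha^2$. Taking $\alpha$ small and $d=\mathrm{dist}(\cdot,\square)$ gives the claim.
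\end{proof}

\subsection{Fourier multipliers}

Let $\theta_k(p)=\theta(p/k)$, where $\theta$ is smooth and radial, $0\le\theta\le1$, $\theta=1$ on $\{|p|\le1\}$ and $\theta=0$ on $\{|p|\ge2\}$. Throughout,
$$k=L^{20},$$
and $k_0\ge1$ is a constant such that the symbol of $\CC_0$ satisfies $4s\,\CC_0(p)\le1$ for $|p|\ge k_0$. Let $\Pi$ be the projection onto the modes $|p|\ge k_0$. Suppose a symbol $\MM$ is supported in $\{|p|\le2k\}$ and satisfies $|\partial^\beta\MM|\lesssim_\beta A$ for all $\beta$. Commuting with polynomials in $x$ and periodizing gives, for every $N$,
\begin{equation}\label{loc}
\|1_\square\MM1_{\square'}\|_{L^2\to L^2}\lesssim_NA\,(1+\mathrm{dist}(\square,\square'))^{-N}.
\end{equation}
We say that $\MM$ is \emph{of order one} if it is supported in $\{k_0\le|p|\le2k\}$ and $|\partial^\beta\MM(p)|\lesssim_\beta|p|$ for all $\beta$.

\section{Structure of the subsolutions}

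Let $\phi$ have law $\nu$, let $\xi$ be an independent spatial white noise, and put
$$j=s\phi+\sqrt s\,\xi .$$
Let $\gamma$ be the law of $\sqrt s\,\xi$. Then the law of $j$ is proportional to $e^W\gamma$, and the conditional law of $\phi$ given $j$ is $\nu_*^j$.

We reweight the joint law of $(\phi,j)$ by $e^{\Theta(j)}$, where
$$\Theta(j)=s^{-1}\la h,j\ra+\Psi(j)$$
and $\Psi$ is smooth and bounded, with bounded derivatives. Write $\mathbf P$, $\mathbf E$ for the reweighted law and its expectation. Let $\pi$ be the law of $\phi$ and $\rho$ the law of $j$ under $\mathbf P$. If $\Psi=0$, then $\pi=\nu_h$. The term $\Psi$ will be used to select a metastable phase. We call $\Theta$ \emph{admissible} if, for some constant $c_1>0$,
\begin{equation}\label{adm}
|sD\Theta|\le1,\qquad|sD\Psi|\le1,\qquad\|\nabla h\|\le1,\qquad\rho(D\Psi\ne0)\le e^{-c_1L^2}.
\end{equation}

The reweighting does not change the conditional law of $\phi$ given $j$. Hence $m(j)=\mathbf E[\phi\,|\,j]$, and
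$$\pi(F)=\rho(\hat F),\qquad\text{where }\hat F(j)=\nu_*^j(F).$$
Differentiating $d\pi/d\nu\propto\E e^{\Theta(s\phi+\sqrt s\xi)}$ gives
\begin{equation}\label{force}
D\log\frac{d\pi}{d\nu}=\mathbf E[h+sD\Psi(j)\,|\,\phi],\qquad\pi(\LL F)=-\mathbf E\la DF(\phi),h+sD\Psi(j)\ra .
\end{equation}
For admissible $\Theta$, FKG gives $\nu_{-1}\le\pi\le\nu_1$, so \eqref{mom} applies to $\pi$. For $x\in\mathbb R^3$ let $\pi_x,\rho_x$ be the translates of $\pi,\rho$ by a lattice point nearest to $x$. They come from the translated $\Theta$, which is again admissible.

Next we move $\rho$ in the direction of a unit vector $e$. Let $X$ be the antisymmetric operator with symbol $-i(e\cdot p)\theta_k(p)$, and let $T_a=e^{aX}$. The map $T_a$ is orthogonal and acts on the modes $|p|\le k$ as translation by $ae$. Its velocity field $Xj$ is far too large for our purposes, but we are free to add any vector field that preserves $\rho$. Set
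$$U(j)=m(j)-\CC_0j,\qquad K=\frac{1-\theta_{k_0}}{1-s\CC_0},$$
\begin{equation}\label{V}
V(j)=X\big[sK\,U(j)+\theta_{k_0}j+sK\,D\Theta(j)\big].
\end{equation}

\begin{lemma}\label{transport}
For every smooth function $H$ with bounded first and second derivatives,
$$\frac d{da}\rho(H\circ T_a)=\int\la DH(T_aj),T_aV(j)\ra\,\rho(dj).$$
\end{lemma}

\begin{proof}
The identity is clear with $Xj$ in place of $V(j)$. The logarithmic gradient of the density of $\rho$ is $D\log\rho=-j/s+m+D\Theta$. By the definition of $K$ we have $(1-K)j+sKm=sKU+\theta_{k_0}j$, and therefore
$$V(j)-Xj=sXK\,D\log\rho .$$
Put $H_a=H\circ T_a$. Integration by parts gives $\rho\la DH_a,XK\,D\log\rho\ra=-\rho\big(\mathrm{tr}(XK\,D^2H_a)\big)$. This vanishes, because $XK$ is antisymmetric and $D^2H_a$ is symmetric.
\end{proof}

\section{Uniform estimates}

Fix $\delta\in(0,1)$, and let $\ell$ be a power of $2$ comparable to $L^{\delta/20}$. Assumption \ref{ass} is not used in Sections 4.1--4.5.

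\subsection{Bound for $D\hat F$ in terms of $DF$}

\begin{lemma}\label{resp}
Let $F$ be smooth and increasing, with bounded gradient and $|F|\le1$. Then, for every $j$,
$$\|D\hat F(j)\|\lesssim1,\qquad\sum_z\|D\hat F(j)\|_z\lesssim\nu_*^j\la DF,1\ra .$$
\end{lemma}

\begin{proof}
The derivative $\la D\hat F,f\ra$ is the covariance of $F$ and $\phi(f)$ under $\nu_*^j$. By Lemma \ref{ref} it is at most $\sqrt\chi\|f\|$, which is the first bound.

For the second bound let $m_t(J)$ be the mean of the measure proportional to $e^{-t\|\phi\|^2/2}\nu_*^J$. With a cylindrical Brownian motion $\mathsf B$, solve
$$dJ_t=m_t(J_t)\,dt+d\mathsf B_t,\qquad J_0=j .$$
This is stochastic localization [Eld13]. The process $J$ has the law of $j+t\phi+\mathsf B_t$ with $\phi\sim\nu_*^j$ independent of $\mathsf B$. In particular $J_t/t$ converges to a variable $\phi^j$ with law $\nu_*^j$.

Let $f\ge0$, and let $w_t$ be the difference of the solutions started from $j+f$ and $j$ with the same $\mathsf B$. Then $\dot w_t=\Sigma_tw_t$, where $0\le\Sigma_t\le G^t$ as kernels by Lemma \ref{ref} i). Convolution operators commute, and $\exp(\int_0^t\CC^rdr)=1+t\CC^0$. Hence
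$$0\le w_t\le\exp\Big(\int_0^tG^rdr\Big)f=(1+t\CC^0)\exp\Big(\int_0^t(G^r-\CC^r)\,dr\Big)f .$$
Dividing by $t$ and letting $t\to\infty$ gives $0\le\phi^{j+f}-\phi^j\le\mathcal K*f$. By Lemma \ref{ref} ii), $\mathcal K$ is the convolution of $\CC^0$ with a kernel of bounded $L^1$ norm. In three dimensions $\sum_z\|\CC^0(x-\cdot)\|_z\lesssim1$, so the same bound holds for $\mathcal K$. Since $F$ is increasing, letting $f\to0$ yields
$$0\le D\hat F(j)(y)\le\int\nu_*^j\big(DF(x)\big)\,\mathcal K(x-y)\,dx .$$
The claim follows from Minkowski's inequality.
\end{proof}

\subsection{Bound for $U$ in $H^1$}

As $\eps\to0$, neither $m(j)$ nor $\CC_0j$ stays bounded in $H^1$. Their difference does, because Gaussian domination is almost an equality at high frequencies.

\begin{lemma}\label{glob}
There is a function $Z\ge0$ such that, for all $j,j'$ and $q<\infty$,
$$\|\nabla\Pi U(j)\|\le Z(j),\qquad|Z(j)-Z(j')|\lesssim\|j-j'\|,\qquad\|Z\|_{L^q(\gamma)}\lesssim_qL^{3/2}.$$
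\end{lemma}

\begin{proof}
Write $j_2=\Pi j$ and $j_1=j-j_2$. Put
$$\Gamma(j_2)=\tfrac12\la j_2,\CC_0j_2\ra-W(j_2),\qquad Z(j)^2=2\Gamma(j_2)+\chi\|j_1\|^2 .$$
By Lemma \ref{ref} iii), $\Gamma\ge0$. For $f=\Pi f$, the same lemma and the convexity of $W$ give
$$W(j)+\la m(j),f-j\ra\le W(f)\le\tfrac12\la f,\CC_0f\ra .$$
Optimizing over $f$ we get $\frac12\|\nabla\Pi m(j)\|^2\le\la m(j),j\ra-W(j)$. Expanding the square,
$$\tfrac12\|\nabla\Pi U(j)\|^2\le\la m(j),j_1\ra-W(j)+\tfrac12\la j_2,\CC_0j_2\ra\le\tfrac12Z(j)^2 .$$
The last step uses $W(j_2)\le W(j)-\la m(j),j_1\ra+\frac\chi2\|j_1\|^2$, which holds because $D^2W\le\chi$. This proves the first bound.

The gradient of $\Gamma$ is $-\Pi U(j_2)$. By the first bound, applied to $j_2$, its norm is $\lesssim\Gamma(j_2)^{1/2}$. Hence $\Gamma^{1/2}$ and $Z$ are Lipschitz with bounded constants.

For the last bound, Jensen's inequality and Lemma \ref{ref} ii) give
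$$\gamma\big(e^{W(j_2)}\big)=\nu_*\big(e^{\frac s2\|\Pi\phi\|^2}\big)\ge\exp\big(\tfrac s2\mathrm{tr}(\Pi G)\big)\ge\exp\big(\tfrac s2\mathrm{tr}(\Pi\CC_0)-CL^3\big).$$
Since $\sum_{|p|\ge k_0}|p|^{-4}\lesssim L^3$, we also have
$$\gamma\big(e^{\la j_2,\CC_0j_2\ra}\big)=\det(1-2s\Pi\CC_0)^{-1/2}\le\exp\big(s\,\mathrm{tr}(\Pi\CC_0)+CL^3\big).$$
By the Cauchy--Schwarz inequality, $\gamma(e^{-2\Gamma})\ge e^{-CL^3}$. Hence $\gamma(\Gamma\le C'L^3)\ge e^{-C'L^3}$ for some $C'$. Gaussian concentration for the Lipschitz function $\Gamma^{1/2}$ now shows that its median, and then each of its $L^q$ norms, is $\lesssim L^{3/2}$. The same is clearly true of $\|j_1\|$.
\end{proof}

\subsection{Bound for $U$ on a single block}

\begin{lemma}\label{local}
Let $\MM$ be of order one and $q\ge2$. Let $\zeta$ have law $\gamma$, and let $v$ be any random field on the same probability space. Put $\mathfrak a=\max_z\big\|\|v\|_z\big\|_{L^q}$. Then, for every $z$,
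$$\big\|\,\|\MM U(\zeta+v)\|_z\big\|_{L^q}\lesssim_q\ell^{3/2}(1+\mathfrak a).$$
\end{lemma}

\begin{proof}
Let $Y_z(j)=\|\MM U(j)\|_z$, and let $Q_z$ be the cube of side $\ell$ centred at $z$. By Lemma \ref{glob}, $\sum_zY_z^2\lesssim Z^2$. By Lemma \ref{ref} i), $|m(j+w)-m(j)|\le G*|w|$. Combining this with Lemma \ref{ref} iv) and with \eqref{loc} for $A=k$ and $N$ large, we obtain
\begin{equation}\label{far}
|Y_z(j+w)-Y_z(j)|\le L^{-2}\|w\|\qquad\text{if $w=0$ on $Q_z$}.
\end{equation}

Choose $n\gtrsim(L/\ell)^3$ integer points $z_i$ whose cubes $Q_{z_i}$ are disjoint. Let $w_i$ be supported in $Q_{z_i}$, and let $w=\sum_iw_i$. By \eqref{far} and the Lipschitz bound for $Z$, there is a constant $A$ such that
\begin{equation}\label{sum}
\sum_iY_{z_i}(j+w_i)^2\le2\sum_iY_{z_i}(j+w)^2+2\|w\|^2\le A^2\Big(Z(j)^2+\sum_i\|w_i\|^2\Big).
\end{equation}
With this $A$ define
$$\tilde Y_z(j)=\sup\big\{Y_z(j+w)-A\|w\|:\ w\text{ supported in }Q_z\big\}\ge0 .$$
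Since $(x-y)^2\le x^2-y^2$ for $x\ge y\ge0$, \eqref{sum} gives $\sum_i\tilde Y_{z_i}^2\le A^2Z^2$. The $\tilde Y_z$ all have the same law under $\gamma$, so $\gamma(\tilde Y_z^2)\lesssim L^3/n\lesssim\ell^3$.

By its definition and \eqref{far}, $\tilde Y_z$ satisfies
$$|\tilde Y_z(j+w)-\tilde Y_z(j)|\le A\|w1_{Q_z}\|+L^{-2}\|w\| .$$
Gaussian concentration therefore gives $\|\tilde Y_z\|_{L^q(\gamma)}\lesssim_q\ell^{3/2}$. Finally,
$$Y_z(\zeta+v)\le\tilde Y_z(\zeta)+A\|v1_{Q_z}\|+L^{-2}\|v\|,$$
and the last two terms have $L^q$ norm $\lesssim\ell^{3/2}\mathfrak a$.
\end{proof}

\subsection{Bound for $V$}

\begin{lemma}\label{Vbound}
Let $\Theta$ be admissible, $|a|\le1$ and $q<\infty$. Then

i) $\max_z\big\|\,\|T_aV\|_z\big\|_{L^q(\rho)}\lesssim_q\ell^8$;

ii) $\|(T_a)_*\rho_x-\rho_{x+ae}\|_{TV}\lesssim L^{-8}$ for every $x\in\mathbb R^3$;

iii) $\rho(\|m\|^2)\lesssim L^3$.
\end{lemma}

\begin{proof}
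We may assume $q\ge2$. The measure $\rho$ is invariant for
$$dj_t=\big(-j_t+s(m+D\Theta)(j_t)\big)dt+\sqrt{2s}\,d\mathsf B_t .$$
Variation of constants for the stationary solution gives $j_0=\zeta+v$, where $\zeta$ has law $\gamma$ and $v=s\int_{-\infty}^0e^t(m+D\Theta)(j_t)\,dt$. Thus
$$\mathfrak a:=\max_z\big\|\|v\|_z\big\|_{L^q}\le1+s\max_z\big\|\|m\|_z\big\|_{L^q(\rho)},$$
and $\mathfrak a$ is finite for fixed $\eps$. For $k_0\le k_1\le k$ we split
$$m=\theta_{k_1}m+(\theta_k-\theta_{k_1})m+(1-\theta_k)m$$
and estimate the $L^q$ norm of $\|\cdot\|_z$ for each term.

The first term equals $\mathbf E[\theta_{k_1}\phi\,|\,j]$. The kernel of $\theta_{k_1}$ is $\lesssim k_1^3(1+|x|)^{-4}$, so \eqref{mom} bounds this term by $Ck_1^3$.

In the second term write $m=U(\zeta+v)+\CC_0\zeta+\CC_0v$. The multiplier $k_1(\theta_k-\theta_{k_1})$ is of order one. By Lemma \ref{local}, a Gaussian computation and \eqref{loc}, this term is
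$$\lesssim\ell^{3/2}(1+\mathfrak a)k_1^{-1}+1+\mathfrak ak_1^{-2}.$$

For the third term let $\Pi_>$ be the projection onto the modes $|p|>k$. By Lemma \ref{glob},
\begin{equation}\label{high}
\big\|\,\|\Pi_>m\|\,\big\|_{L^q(\rho)}\lesssim k^{-1}\|Z(\zeta+v)\|_{L^q}+\big\|\,\|\Pi_>\CC_0(\zeta+v)\|\,\big\|_{L^q}\lesssim\frac{L^{3/2}(1+\mathfrak a)}k+\Big(\frac{L^3}k\Big)^{1/2}.
\end{equation}
Taking $k_1=\ell^2$ we find $\mathfrak a\le C\ell^6+\frac12\mathfrak a$ for large $L$. Hence $\mathfrak a\lesssim\ell^6$.

i) We treat the three terms of \eqref{V}. The multiplier $T_aXK$ is of order one, so by Lemma \ref{local} the first term is $\lesssim\ell^{3/2}(1+\mathfrak a)\lesssim\ell^8$. By \eqref{loc} the second is $\lesssim1+\mathfrak a$. In the third, $\|XKh\|\lesssim\|\nabla h\|\le1$. Also $\|XKD\Psi\|\lesssim kL^{3/2}1_{D\Psi\ne0}$, which is negligible by \eqref{adm}.

ii) Let $\rho_\le$ and $\gamma_>$ be the marginals of $\rho$ on the modes $|p|\le k$ and of $\gamma$ on the modes $|p|>k$. We apply the Gaussian logarithmic Sobolev inequality to the conditional law of the high modes. With Pinsker's inequality, \eqref{adm} and \eqref{high} it gives
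$$\|\rho-\rho_\le\otimes\gamma_>\|_{TV}^2\lesssim\rho\big(\|\Pi_>(m+D\Theta)\|^2\big)\lesssim L^3/k=L^{-17}.$$
So we may replace $\rho$ by $\rho_\le\otimes\gamma_>$. Both $T_a$ and the lattice translations preserve $\gamma_>$. On the low modes, the two maps being compared differ by a rotation within $O(k\eps)$ of the identity. The measure $\rho_\le$ lives on a space whose dimension does not depend on $\eps$, and its second moment and Fisher information are bounded uniformly in $\eps$. Hence the effect of this rotation in total variation tends to $0$ as $\eps\to0$.

iii) Now we use global norms and a constant $k_1$. As above,
$$\|m\|\le\|\theta_{k_1}m\|+\frac C{k_1}\big(Z(\zeta)+\|v\|\big)+\|(1-\theta_{k_1})\CC_0\zeta\|+\frac C{k_1^2}\|v\| .$$
The terms without $v$ have second moment $\lesssim_{k_1}L^3$. Moreover $\E\|v\|^2\lesssim L^3+\rho(\|m\|^2)$. For $k_1$ a large constant, the terms with $v$ are absorbed into the left side.
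\end{proof}

\subsection{Maximum principle}

Put $\bar\pi_a=L\int_a^{a+1/L}\pi_{a'e}\,da'$. The next proposition says that a measure held in a negative field $-\eta$ can be moved at speed $\eta L^{-\delta}$ and still stay below the zero field dynamics.

\begin{proposition}\label{max}
Let $\Theta$ be admissible, with $h\le-\eta<0$. Let $0<r\le4L$ and
$$rL^\delta/\eta\le T\le e^{c_1L^2/4}.$$
Then every smooth increasing $F$ with bounded gradient and $|F|\le1$ satisfies
$$\bar\pi_0(P_TF)\ge\bar\pi_r(F)-o(1),$$
uniformly in $F$, $e$, $r$ and $T$.
\end{proposition}

\begin{proof}
The function $F_t=P_tF$ is increasing and has the same properties as $F$. Put
$$N(t,a)=\bar\pi_a\la DF_t,1\ra\ge0 .$$

\emph{Derivative in time.} By \eqref{force}, \eqref{adm} and the Cauchy--Schwarz inequality,
\begin{equation}\label{dt}
\partial_t\bar\pi_a(F_t)=\bar\pi_a(\LL F_t)\ge\eta N(t,a)-L^{3/2}e^{-c_1L^2/2}\,\bar\pi_a(\|DF_t\|^2)^{1/2}.
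\end{equation}

\emph{Derivative in space.} For almost every $a$,
$$\partial_a\bar\pi_a(F_t)=L\big(\rho_{(a+1/L)e}(\hat F_t)-\rho_{ae}(\hat F_t)\big).$$
By Lemma \ref{Vbound} ii) and Lemma \ref{transport}, this equals
$$L\int_0^{1/L}\!\!\int\la D\hat F_t(T_{a'}j),T_{a'}V(j)\ra\,\rho_{ae}(dj)\,da'+O(L^{-7}),$$
where $V$ is the vector field of the translated $\Theta$. Since $\ell^8\lesssim L^{2\delta/5}$, Lemma \ref{Vbound} i) shows that $\max_z\|T_{a'}V\|_z\le L^{\delta/2}$ outside an event whose probability is smaller than any power of $L$. The contribution of that event is negligible, because $\|D\hat F_t\|\lesssim1$. Outside it the integrand is at most $L^{\delta/2}S(T_{a'}j)$, where
$$S=\sum_z\|D\hat F_t\|_z\lesssim L^{3/2}.$$
By Lemma \ref{Vbound} ii), the law of $T_{a'}j$ may be replaced by $\rho_{(a+a')e}$, with an error $O(L^{-6})$. Lemma \ref{resp} then gives
\begin{equation}\label{da}
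\partial_a\bar\pi_a(F_t)\le CL^{\delta/2}N(t,a)+CL^{-6}.
\end{equation}

\emph{Conclusion.} Let $u=r/T\le\eta L^{-\delta}$, so that $uCL^{\delta/2}\le\eta$ for large $L$. We differentiate $t\mapsto\bar\pi_{ut}(F_{T-t})$. By \eqref{dt} and \eqref{da}, the terms containing $N$ add up to a nonpositive quantity. Therefore
\begin{equation}\label{fin}
\bar\pi_r(F)-\bar\pi_0(P_TF)\le CrL^{-6}+L^{3/2}e^{-c_1L^2/2}(TI)^{1/2},\qquad I=\int_0^T\bar\pi_{ut}(\|DF_{T-t}\|^2)\,dt .
\end{equation}
It remains to bound $I$. We have $-2F_t\LL F_t=2\|DF_t\|^2-\LL(F_t^2)$. By \eqref{force},
$$\bar\pi_a(\LL(F_t^2))\le\bar\pi_a(\|DF_t\|^2)+L^3,\qquad\text{and}\qquad|\partial_a\bar\pi_a(F_t^2)|\le L .$$
Hence
$$\frac d{dt}\bar\pi_{ut}(F_{T-t}^2)\ge\bar\pi_{ut}(\|DF_{T-t}\|^2)-L^3-uL ,$$
so $I\lesssim(1+T)L^3$. The right side of \eqref{fin} is thus $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

In this subsection the constants $c$ and $C$ do not depend on $\kappa$. Call a cube of blocks \emph{pure} if at least $99.95\%$ of its blocks are good and have a common sign. A pure cube $Q$ has $|\sigma_Q|\ge0.999$. By Lemma \ref{pure}, disjoint cubes $Q_1,\dots,Q_n$ of any large side $l\le L$ satisfy
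\begin{equation}\label{pp}
\nu(\text{none of $Q_1,\dots,Q_n$ is pure})\le e^{-cl^2n}.
\end{equation}

\medskip\noindent\emph{Proof of \eqref{up}.} We first construct the subsolution. Let $0\le\chi_B\le1$ be equal to $1$ within distance $1$ of $B$, supported in the concentric cube of side $2R$, and such that $|\nabla\chi_B|\lesssim1/R$. Let $\psi$ be smooth with $0\le\psi'\le1$, $\psi=0$ on $[\frac12,1]$ and $\psi\le-\frac12$ on $[-1,-\frac12]$. Set
$$\eta=\frac\kappa L,\qquad h=-\eta-2g\chi_B,\qquad\Psi(j)=\frac{gL^3}{\|\varsigma'\|_\infty}\,\psi\big(\sigma(j/s)\big).$$
Then $\Psi\le0$, $0\le sD\Psi\le g$ and $\|h\|_{L^1}\le17\kappa L^2$. The first three conditions in \eqref{adm} hold for large $L$.

To check the last one, let $\mathbf P_0$ be the joint law of $(\phi,j)$ before reweighting. Let $\Omega_\pm$ be the event that the whole torus is pure with sign $\pm$ and that $|j(\square)/s-\phi(\square)|>m_0$ for at most $10^{-3}L^3$ blocks. By \eqref{pp}, the choice of $s$ and symmetry,
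$$\mathbf P_0(\Omega_+\cup\Omega_-)\ge1-e^{-cL^2},\qquad\mathbf P_0(\Omega_+)\ge\tfrac13 .$$
On $\Omega_\pm$ we have $\pm\sigma(j/s)\ge0.99$. Thus $\Psi=0$ and $D\Psi=0$ on $\Omega_+$, while $\Psi\le-cL^2/\kappa^2$ on $\Omega_-$. By \eqref{mom}, for large $L$,
$$\mathbf E_0e^{\pm2\la h,j\ra/s}=e^{2\|h\|^2/s}\,\nu\big(e^{\pm2\phi(h)}\big)\le e^{C\kappa L^2}.$$
The Cauchy--Schwarz inequality now gives $\mathbf E_0e^\Theta\ge\frac19e^{-C\kappa L^2}$, and then
$$\mathbf P(\Omega_+^c)\le9e^{2C\kappa L^2}\big(e^{-cL^2/2}+e^{-cL^2/\kappa^2}\big)\le e^{-c_1L^2}$$
for some $c_1>0$, provided $\kappa$ is small. So $\Theta$ is admissible, and $\pi(\sigma)\ge0.999-o(1)$.

The average of $\pi_x(\sigma_B)$ over the integer points $x$ of the torus is $\pi(\sigma)$. Hence there is $x=re\in\mathbb Z^3$ with $0<r\le4L$ and $\pi_x(\sigma_B)\ge0.999-o(1)$. By the remark after \eqref{mom}, a further translation of length $O(1/L)$ changes this by $o(1)$. So $\bar\pi_r(\sigma_B)\ge0.99$.

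For $|y|\le1/2$ we have $h(\cdot-y)+g\le h_0$. By \eqref{force} and FKG it follows that $\bar\pi_0\le\nu_{h_0}$. Apply Proposition \ref{max} with $\delta/2$ in place of $\delta$. For $L^{2+\delta}\le t\le e^{c_1L^2/4}$ we obtain
$$\nu_{h_0}(P_t\sigma_B)\ge\bar\pi_0(P_t\sigma_B)\ge\bar\pi_r(\sigma_B)-o(1)\ge0.98 .$$
Together with \eqref{ps} this proves \eqref{up}.\hfill$\Box$

\medskip\noindent\emph{Proof of \eqref{low}.} We first show that the droplet is present at time $0$. Let $g'=g/\|\varsigma'\|_\infty$. By FKG, $\nu_{-g}$ is dominated by the measure proportional to $e^{-g'L^3\sigma}\nu$. Since $\nu(\sigma\le-0.999)\ge\frac13$, the latter gives probability $1-o(1)$ to $\{\sigma\le-0.998\}$. By translation invariance,
\begin{equation}\label{minus}
\nu_{-g}(1+\sigma_B)\le0.002+o(1).
\end{equation}
Let $w=\sqrt\kappa\,g1_B$. We use the convexity of $\FF$, the Griffiths inequality and Lemma \ref{area}, and then FKG and GHS:
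\begin{align*}
\nu_{h_0}(\phi(w))&\le\FF[h_0+w]-\FF[h_0]\le\FF[g-w]-\FF[g]+CR^2\\
&\le-\nu_{g-w}(\phi(w))+CR^2\le-\sqrt\kappa\,gR^3(1-\sqrt\kappa)\,\mathfrak m(g)+CR^2 .
\end{align*}
Since $gR=1/\kappa$, this shows $(\nu_{h_0}-\nu_{-g})(\phi(1_B))\le C\sqrt\kappa\,|B|$. Now $\nu_{h_0}\ge\nu_{-g}$, and $\|\varsigma'\|_\infty\phi(1_B)/|B|-\sigma_B$ is increasing. With \eqref{minus} we get, for small $\kappa$ and large $L$,
\begin{equation}\label{init}
\nu_{h_0}(1+\sigma_B)\le0.005 .
\end{equation}

Next we show that the droplet persists. Let $l$ be a power of $2$ comparable to $L^{\delta/4}$, and tile $B$ by cubes $Q$ of side $l$. Let $0\le\vartheta\le1$ be smooth, with $\vartheta=0$ on $[-1,-0.9]$ and $\vartheta=1$ on $[0,1]$. Put
$$\Xi=l^3\sum_Q\vartheta(\sigma_Q).$$
From $\vartheta(y)\le10(1+y)$ and $1+y\le0.1+2\vartheta(y)$ we get
\begin{equation}\label{xi}
\Xi/|B|\le10(1+\sigma_B),\qquad1+\sigma_B\le0.1+2\,\Xi/|B| .
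\end{equation}
Let $\mathcal N$ be the number of cubes $Q$ that are not pure. Pure cubes do not contribute to $D\Xi$, so $\|D\Xi\|^2\le C_0l^3\mathcal N$ for a constant $C_0$. By \eqref{pp},
$$\nu(e^{\mathcal N})\le\big(1+(e-1)e^{-cl^2}\big)^{L^3}\le2 .$$

For the stationary process, the forward-backward decomposition [LZ88] reads $\Xi(\phi_t)-\Xi(\phi_0)=\frac12(M_t-M'_t)$. Here $M$ and $M'$ are martingales for the process and for its time reversal, each with total bracket $2\int_0^t\|D\Xi(\phi_u)\|^2du$. Take $b=(4C_0tl^3)^{-1/2}$. The Cauchy--Schwarz inequality, the exponential martingale bound and Jensen's inequality in time give
$$\E_\nu e^{b(\Xi(\phi_t)-\Xi(\phi_0))}\le\nu\big(e^{4b^2t\|D\Xi\|^2}\big)^{1/2}\le2 .$$
The relative entropy of $\nu_{h_0}$ with respect to $\nu$ is at most $\nu_{h_0}(\phi(h_0))\le CgL^3$. By the entropy inequality, for $0<t\le L^{2-\delta}$,
$$\nu_{h_0}(P_t\Xi)-\nu_{h_0}(\Xi)\le C\kappa^{-2}L^2(tl^3)^{1/2}=o(L^3).$$
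With \eqref{init} and \eqref{xi} we conclude that $1+\nu_{h_0}(P_t\sigma_B)\le0.2+o(1)$. By \eqref{ps}, this proves \eqref{low}.\hfill$\Box$

\appendix
\section{Equilibrium estimates}

\subsection{Pure cubes}

\begin{lemma}\label{pure}
There is an absolute constant $b_0$ such that Assumption \ref{ass} implies \eqref{pp}.
\end{lemma}

\begin{proof}
Let $Q$ be a cube of side $l$. A \emph{contour} is a $*$-connected component of the set of bad blocks in $Q$, and $|\mathfrak c|$ denotes the number of blocks in a contour $\mathfrak c$. Put
$$\omega(\mathfrak c)=l^{-1}\min(|\mathfrak c|^{3/2},l^3)\le|\mathfrak c| .$$
We claim that $Q$ is pure if $\sum_{\mathfrak c}\omega(\mathfrak c)\le c_0l^2$, where $c_0$ is a small absolute constant. Indeed, by the isoperimetric inequality in a cube, each $Q\setminus\mathfrak c$ then has a connected component containing all but $C|\mathfrak c|^{3/2}$ blocks. Two good blocks that are separated by the bad set are separated by a single contour [Tim13]. Hence all but $Cc_0l^3$ blocks lie in one connected set of good blocks. Adjacent good blocks have the same sign, which proves the claim.

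Now expand $\prod_{\mathfrak c}(1+(e^{\omega(\mathfrak c)}-1))$, where the product runs over the contours of $Q_1,\dots,Q_n$, and apply the Peierls bound to each term. A cube contains at most $l^3C^i$ $*$-connected sets of $i$ blocks, and $e^{\omega(\mathfrak c)}-1\le\omega(\mathfrak c)e^{|\mathfrak c|}$. Therefore
$$\nu\big(e^{\sum_{\mathfrak c}\omega(\mathfrak c)}\big)\le\exp\Big(nl^2\sum_{i\ge1}i^{3/2}(Ce^{2-b_0})^i\Big)\le e^{c_0l^2n/2}$$
if $b_0$ is large. Markov's inequality gives \eqref{pp} with $c=c_0/2$.
\end{proof}

\subsection{Cost of a droplet}

\begin{lemma}\label{area}
For $0\le g\le1$ we have $\FF[g(1_{B^c}-1_B)]\ge\FF[g]-CR^2$, where $C$ does not depend on $g$, $R$ or $L$.
\end{lemma}

\begin{proof}
Up to a constant independent of $h$, $\FF[h]$ equals $\log\gamma(e^{W(\cdot+h)})$. By the formula of [BoD98], this is
$$\sup_u\E\Big[W\Big(h+\sqrt s\,\mathsf B_1+\sqrt s\int_0^1u_tdt\Big)-\frac12\int_0^1\|u_t\|^2dt\Big],$$
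where the supremum runs over adapted $u$. Let $u^\pm$ be the optimal (F\"ollmer) drifts for $h=\pm g$, driven by the same $\mathsf B$. Let $j^\pm$ be the corresponding arguments of $W$.

The law of $j^\pm$ is the measure $\rho$ of Section 3 with $h=\pm g$ and $\Psi=0$. The cost $\frac12\E\int\|u^\pm_t\|^2dt$ is its relative entropy with respect to $\gamma$ shifted by $\pm g$. By the Gaussian logarithmic Sobolev inequality and Lemma \ref{Vbound} iii), this entropy is $\lesssim L^3$. By translation invariance, $w=j^+-j^-$ then satisfies $\E\|w\|_z^2\lesssim1$ for every $z$.

For the fields $\pm g(1_{B^c}-1_B)$ use the drifts $u^\pm1_{B^c}+u^\mp1_B$. Their costs add up to the sum of the costs of $u^+$ and $u^-$. Since $\FF$ is even,
$$2\FF[g]-2\FF[g(1_{B^c}-1_B)]\le\E\big[W(j^-+w)+W(j^-)-W(j^-+w1_B)-W(j^-+w1_{B^c})\big].$$
The bracket is a mixed second difference of $W$. By Lemma \ref{ref} i) it is at most $\la|w|1_B,G(|w|1_{B^c})\ra$. By Lemma \ref{ref} iv), the expectation of this is
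$$\lesssim\sum_{\square\subset B}\sum_{\square'\subset B^c}e^{-\alpha\,\mathrm{dist}(\square,\square')}\lesssim R^2 .\qedhere$$
\end{proof}

\begin{thebibliography}{CMST11}\small
\bibitem[AC79]{AC} S. Allen, J. Cahn, A microscopic theory for antiphase boundary motion and its application to antiphase domain coarsening, Acta Metall. 27 (1979).
\bibitem[BD24]{BD} R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, Comm. Pure Appl. Math. 77 (2024).
\bibitem[BFS83]{BFS} D. Brydges, J. Fr\"ohlich, A. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, Comm. Math. Phys. 91 (1983).
\bibitem[BM02]{BM} T. Bodineau, F. Martinelli, Some new results on the kinetic Ising model in a pure phase, J. Stat. Phys. 109 (2002).
\bibitem[BoD98]{BoD} M. Bou\'e, P. Dupuis, A variational representation for certain functionals of Brownian motion, Ann. Probab. 26 (1998).
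\bibitem[CC18]{CC} R. Catellier, K. Chouk, Paracontrolled distributions and the 3-dimensional stochastic quantization equation, Ann. Probab. 46 (2018).
\bibitem[CGW22]{CGW} A. Chandra, T. Gunaratnam, H. Weber, Phase transitions for $\phi^4_3$, Comm. Math. Phys. 392 (2022).
\bibitem[CMST11]{CMST} P. Caputo, F. Martinelli, F. Simenhaus, F. Toninelli, ``Zero'' temperature stochastic 3D Ising model and dimer covering fluctuations, Comm. Pure Appl. Math. 64 (2011).
\bibitem[DHYZ25]{DHYZ} P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.
\bibitem[DSS23]{DSS} J. Ding, J. Song, R. Sun, A new correlation inequality for Ising models with external fields, Probab. Theory Related Fields 186 (2023).
\bibitem[Eld13]{Eld} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013).
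\bibitem[FG19]{FG} M. Furlan, M. Gubinelli, Weak universality for a class of 3d stochastic reaction-diffusion models, Probab. Theory Related Fields 173 (2019).
\bibitem[FoSS02]{FoSS} L. Fontes, R. Schonmann, V. Sidoravicius, Stretched exponential fixation in stochastic Ising models at zero temperature, Comm. Math. Phys. 228 (2002).
\bibitem[FSS76]{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, Comm. Math. Phys. 50 (1976).
\bibitem[Fun99]{Fun} T. Funaki, Singular limit for stochastic reaction-diffusion equation and generation of random interfaces, Acta Math. Sin. 15 (1999).
\bibitem[GH19]{GH} M. Gubinelli, M. Hofmanov\'a, Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space, Comm. Math. Phys. 368 (2019).
\bibitem[GJ87]{GJ} J. Glimm, A. Jaffe, Quantum Physics, 2nd ed., Springer, 1987.
\bibitem[Hai14]{Hai} M. Hairer, A theory of regularity structures, Invent. Math. 198 (2014).
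\bibitem[HM18]{HM} M. Hairer, K. Matetski, Discretisations of rough stochastic PDEs, Ann. Probab. 46 (2018).
\bibitem[HS94]{HS} B. Helffer, J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, J. Stat. Phys. 74 (1994).
\bibitem[HX18]{HX} M. Hairer, W. Xu, Large-scale behavior of three-dimensional continuous phase coexistence models, Comm. Pure Appl. Math. 71 (2018).
\bibitem[Lac13]{Lac} H. Lacoin, Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension, Comm. Math. Phys. 318 (2013).
\bibitem[Lif62]{Lif} I. Lifshitz, Kinetics of ordering during second-order phase transitions, Sov. Phys. JETP 15 (1962).
\bibitem[LMST13]{LMST} E. Lubetzky, F. Martinelli, A. Sly, F. Toninelli, Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality, J. Eur. Math. Soc. 15 (2013).
\bibitem[LZ88]{LZ} T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Ast\'erisque 157--158 (1988).
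\bibitem[MoW20]{MoW} A. Moinat, H. Weber, Space-time localisation for the dynamic $\Phi^4_3$ model, Comm. Pure Appl. Math. 73 (2020).
\bibitem[MW17]{MW} J.-C. Mourrat, H. Weber, The dynamic $\Phi^4_3$ model comes down from infinity, Comm. Math. Phys. 356 (2017).
\bibitem[PW81]{PW} G. Parisi, Y. Wu, Perturbation theory without gauge fixing, Sci. Sinica 24 (1981).
\bibitem[SG73]{SG} B. Simon, R. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, Comm. Math. Phys. 33 (1973).
\bibitem[She24]{She} Y. Shenfeld, Exact renormalization groups and transportation of measures, Ann. Henri Poincar\'e 25 (2024).
\bibitem[Spo93]{Spo} H. Spohn, Interface motion in models with stochastic dynamics, J. Stat. Phys. 71 (1993).
\bibitem[Tim13]{Tim} \'A. Tim\'ar, Boundary-connectivity via graph theory, Proc. Amer. Math. Soc. 141 (2013).
\bibitem[VJ08]{VJ} S. Vaikuntanathan, C. Jarzynski, Escorted free energy simulations, Phys. Rev. Lett. 100 (2008).
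\bibitem[Web10]{Web} H. Weber, On the short time asymptotic of the stochastic Allen--Cahn equation, Ann. Inst. Henri Poincar\'e Probab. Stat. 46 (2010).
\bibitem[ZZ18]{ZZa} R. Zhu, X. Zhu, Lattice approximation to the dynamical $\Phi^4_3$ model, Ann. Probab. 46 (2018).
\bibitem[ZZ23]{ZZb} R. Zhu, X. Zhu, Weak universality of the dynamical $\Phi^4_3$ model on the whole space, Potential Anal. 58 (2023).
\end{thebibliography}

\end{document}
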